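\documentclass[12pt,reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{colonequals}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\sgn}{\operatorname{sign}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\arccosh}{\operatorname{arccosh}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}

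\title[The Sharp Grothendieck Inequality for Quadratic Forms]{The Sharp Grothendieck Inequality for Quadratic Forms on the Cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $K_\gamma^{\R}=\pi-1$, where $K_\gamma^{\R}$ is the best constant in the symmetric Grothendieck inequality of Friedland and Lim for unit vectors and signs. The previous bounds were the real Grothendieck constant from below and $\sinh(\pi/2)$ from above. The proof combines two rounding schemes with different preprocessors. It also shows that hyperplane rounding gets at least $2/\pi$ of the way from the minimum to the maximum of every quadratic polynomial on the cube. This improves Nesterov's ratio $2-\pi/2$ from 1998, and it is optimal unless $\mathrm{NP}\subseteq\mathrm{BPP}$. For cubic polynomials the corresponding threshold is $1/\pi$.
\end{abstract}

\maketitle

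\section{Introduction}

Let $\F\in\{\R,\C\}$, and let $S(E)$ be the unit sphere of a Hilbert space $E$. For an $n\times n$ Hermitian matrix $A=(a_{ij})$ over $\F$, put
\[
 \|A\|_\gamma\colonequals\sup_{x_1,\ldots,x_n\in S(\F^n)}\Big|\sum_{i,j=1}^na_{ij}\ip{x_i}{x_j}\Big|,
 \qquad
 \|A\|_\theta\colonequals\sup_{\epsilon_1,\ldots,\epsilon_n\in S(\F)}\Big|\sum_{i,j=1}^na_{ij}\epsilon_i\overline{\epsilon_j}\Big|,
\]
with inner products linear in the first variable. The symmetric Grothendieck constant $K_\gamma^{\F}$ of Friedland and Lim \cite{FL} is the least $K$ such that
\begin{equation}\label{eq:sym}
 \|A\|_\gamma\leq K\cdot\|A\|_\theta
\end{equation}
for all $n$ and all such $A$. The matrix is not assumed to be positive semidefinite. If the unit spheres on both sides are replaced by unit balls, the least constant is called $K_\Gamma^{\F}$. Matrices of the form $\bigl(\begin{smallmatrix}0&B\\B^*&0\end{smallmatrix}\bigr)$ give back the bilinear inequality of Grothendieck \cite{Groth}, whose constant is $K_G^{\F}$.

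Over $\R$, inequality \eqref{eq:sym} concerns arbitrary polynomials of degree two on $\{-1,1\}^n$, and it is tied to a basic question in nonconvex optimization. Such a polynomial $f$ may take both signs, so approximate maximizers are measured against its range \cite{Vavasis,BR}. A point $y$ has \emph{differential ratio} $\alpha$ if
\begin{equation}\label{eq:diff}
 f(y)-f_{\min}\geq\alpha\,(f_{\max}-f_{\min}).
\end{equation}
Let $\alpha_k$ be the supremum of the $\alpha\in[0,1]$ for which a randomized polynomial-time algorithm, given a polynomial of degree at most $k$ on $\{-1,1\}^n$ with rational coefficients, finds a point satisfying \eqref{eq:diff} with probability at least $2/3$. Thus $\alpha_2$ is the approximation threshold of unconstrained binary quadratic programming. Inequality \eqref{eq:sym} is also related to the theorem of Aaronson, Ambainis, Iraids, Kokainis and Smotrovs \cite{AAIKS} that every bounded quadratic polynomial is, up to a universal factor, the expected output of a one-query quantum algorithm.

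Friedland and Lim \cite{FL} proved that $K_G^{\F}\leq K_\Gamma^{\F}\leq K_\gamma^{\F}$ and that
\[
 K_\gamma^{\R}\leq\sinh(\pi/2)=2.301\ldots,\qquad K_\gamma^{\C}\leq8/\pi-1.
\]
We know of no later improvement of these inequalities; the upper bounds are rederived in Remark \ref{rk:FL}. Since $K_G^{\R}<1.783$ by \cite{Krivine}, a wide gap remained. On the algorithmic side, Nesterov \cite{Nesterov} proved in 1998 that the hyperplane rounding of Goemans and Williamson \cite{GW} attains a fraction $2/\pi$ of the maximum of a positive semidefinite form (see also \cite{Rietz}). For general forms he obtained the differential ratio $2-\pi/2=0.429\ldots$, often quoted as a relative error below $4/7$. Ye \cite{Ye} extended this to the box $[-1,1]^n$. The account of Culus and Toulouse \cite{CT} records $\alpha_2\geq2-\pi/2$ and $\alpha_3\geq1-\pi/4$ as the best algorithmic bounds, and lists the positivity of $\alpha_k$ for $k\geq4$ as open. Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, one has $\alpha_2\leq2/\pi$ by a theorem of Bri\"et, Regev and Saket \cite{BRS}, and $\alpha_3\leq1/2$ by a theorem of H\aa stad \cite{Hastad}.

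We determine the constant in \eqref{eq:sym}.

\begin{theorem}\label{thm:main}
\begin{equation}\label{eq:main}
 \boxed{K_\gamma^{\R}=\pi-1.}
\end{equation}
Moreover, $K_\gamma^{\C}=8/\pi-1$ and $1.96<K_\Gamma^{\R}\leq\pi-1$.
\end{theorem}

In the complex case only the lower bound is new. The real upper bound comes from the following fact: the nonlinear part of hyperplane rounding is itself a multiple of the correlation matrix of a random sign vector.

\begin{theorem}\label{thm:decomp}
Let $x_1,\ldots,x_n\in S(\R^d)$, let $g$ be a standard Gaussian vector in $\R^d$, and put $\epsilon_i\colonequals\sgn\ip{x_i}{g}$. There is a random vector $\delta\in\{-1,1\}^n$ such that
\begin{equation}\label{eq:decomp}
 \E[\epsilon_i\epsilon_j]=\frac2\pi\ip{x_i}{x_j}+\Big(1-\frac2\pi\Big)\E[\delta_i\delta_j],\qquad\forall\,1\leq i,j\leq n.
\end{equation}
\end{theorem}

In particular, Nesterov's $2/\pi$ guarantee holds for every quadratic form that is nonnegative on $\{-1,1\}^n$, whether or not it is positive semidefinite. Theorems \ref{thm:main} and \ref{thm:decomp} lead to sharp answers in both applications above.

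\begin{theorem}\label{thm:threshold}
We have $\alpha_2\geq2/\pi$ and $\alpha_3\geq1/\pi$. Unless $\mathrm{NP}\subseteq\mathrm{BPP}$,
\[
 \alpha_2=\frac2\pi,\qquad\alpha_3=\frac1\pi,\qquad\alpha_k=0\quad\forall\,k\geq4.
\]
The assertions about $\alpha_2$ also hold for quadratic programming over the box $[-1,1]^n$.
\end{theorem}

\begin{theorem}\label{thm:quantum}
If $p\colon\{-1,1\}^n\to[-1,1]$ has degree at most two, then $p/(\pi-1)$ is the expected output of a one-query quantum algorithm with outputs in $\{-1,1\}$. No smaller positive constant can replace $\pi-1$ for all $n$ and $p$.
\end{theorem}

For bilinear forms, the optimal constant in Theorem \ref{thm:quantum} is known to be $K_G^{\R}$; see \cite{AAIKS,ABP,BEG}.

The proof of the upper bound resembles a construction in the work of Heilman, Jones and Malavolta on the complex Grothendieck constant \cite{HJM}. Earlier mixed rounding schemes, such as the one in \cite{BMMN}, share one Krivine-type preprocessor \cite{Krivine} among all branches. In \cite{HJM} different branches have different preprocessors, and the nonlinear terms of the branches nearly cancel. One of those preprocessors has a small linear term and a dominant cubic term.

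Our scheme has two branches, which enter with opposite signs. The first is plain hyperplane rounding. The second is hyperplane rounding after the preprocessor
\begin{equation}\label{eq:rho-intro}
 \rho(t)\colonequals\sin\Big(\frac{\pi}{\pi-2}\,(\arcsin t-t)\Big),
\end{equation}
which has no linear term, and which cancels all nonlinear terms of the first branch exactly. The quadratic setting imposes a constraint that is absent from \cite{HJM}. There is only one family of vectors, so a preprocessor must have nonnegative Taylor coefficients, and a bound on their $\ell_1$ norm is not enough. The main step is to prove that \eqref{eq:rho-intro} has this property. We compute the coefficients through degree $11$ and bound the others by a contour integral, a method that Haagerup \cite{Haagerup} used to find the signs of the coefficients of a different function. No computer assistance is needed.

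The lower bounds use a discrete version of the operator $P_1-\lambda I$ of Davie \cite{Davie} and Reeds \cite{Reeds}, where $P_1$ is the projection onto linear functions. We choose $\lambda$ to center the range of the scalar quadratic form at zero.

\subsection{A Remaining Problem}
We do not determine the ball constant $K_\Gamma^{\R}$. Theorem \ref{thm:main} improves both of its previous bounds and shows that it is strictly larger than $K_G^{\R}$. We do not know whether it is strictly smaller than $\pi-1$.

\section{Preliminaries on Nesterov's Approach}

A \emph{correlation matrix} is a real positive semidefinite matrix with unit diagonal, or equivalently the Gram matrix of a family of real unit vectors. Write $\ip AX\colonequals\sum_{i,j}a_{ij}X_{ij}$, and set $\sgn(0)\colonequals1$. For real unit vectors $x,y$ and a standard Gaussian vector $g$, Grothendieck's identity (see \cite{Groth,GW}) says that
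\begin{equation}\label{eq:h}
 \E\bigl[\sgn\ip xg\,\sgn\ip yg\bigr]=h(\ip xy),\qquad h(t)\colonequals\frac2\pi\arcsin t.
\end{equation}
The nonlinear part of the arcsine is
\begin{equation}\label{eq:u}
 u(t)\colonequals\arcsin t-t=\sum_{k\geq1}\frac{\binom{2k}{k}}{4^k(2k+1)}\,t^{2k+1}.
\end{equation}
It is odd and increasing on $[-1,1]$, and $u(1)=\pi/2-1$.

We recall how the ratio $2-\pi/2$ arises. Let $f(y)=y^TAy$ on $\{-1,1\}^n$, and let $s_{\max}$ and $s_{\min}$ be the extreme values of $\ip AX$ over correlation matrices. Let $\epsilon$ be the hyperplane rounding of a maximizer $X$. By \eqref{eq:h} and \eqref{eq:u},
\begin{equation}\label{eq:nesterov}
 \E f(\epsilon)=\frac2\pi s_{\max}+\Big(1-\frac2\pi\Big)\ip AY,\qquad Y_{ij}\colonequals\frac{u(X_{ij})}{u(1)}.
\end{equation}
The Schur product theorem shows that $Y$ is a correlation matrix, so $\ip AY\geq s_{\min}$. The same argument for $-A$ gives $f_{\min}\leq\frac2\pi s_{\min}+(1-\frac2\pi)s_{\max}$. Eliminating $s_{\min}$ yields
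\[
 \E f(\epsilon)\geq\Big(2-\frac\pi2\Big)s_{\max}+\Big(\frac\pi2-1\Big)f_{\min}.
\]
The loss comes from the bound $\ip AY\geq s_{\min}$. Theorem \ref{thm:decomp} replaces it by $\ip AY\geq f_{\min}$.

\section{General Results on Symmetric Kernels}

The next definition is the one-family version of the rounding kernels of \cite{HJM}. The two lemmas that follow it are standard.

\begin{definition}
A function $K\colon[-1,1]\to[-1,1]$ is a \textbf{symmetric rounding kernel} if, for every $n$ and every $n\times n$ correlation matrix $X$, there is a random vector $\epsilon\in\{-1,1\}^n$ with
\begin{equation}\label{eq:valid}
 \E[\epsilon_i\epsilon_j]=K(X_{ij}),\qquad\forall\,1\leq i,j\leq n.
\end{equation}
A \textbf{symmetric preprocessor} is a function $\sigma(t)=\sum_{m\geq0}c_mt^m$ on $[-1,1]$ with $c_m\geq0$ for all $m$ and $\sum_mc_m=1$.
\end{definition}

\begin{lemma}[Signed Mixtures]\label{lem:bound}
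Let $K_1,K_2,\ldots$ be symmetric rounding kernels, and let $(b_r)$ be an absolutely summable real sequence with $\sum_rb_rK_r(t)=t$ for all $t\in[-1,1]$. Then $K_\gamma^{\R}$ and $K_\Gamma^{\R}$ are at most $\sum_r|b_r|$.
\end{lemma}

\begin{proof}
Write given vectors in the unit ball as $\ell_ix_i$, with $0\leq\ell_i\leq1$ and $\|x_i\|=1$. Let $\epsilon^{(r)}$ satisfy \eqref{eq:valid} for $K_r$ and the Gram matrix of $x_1,\ldots,x_n$. Then
\[
 \sum_{i,j}a_{ij}\ip{\ell_ix_i}{\ell_jx_j}
 =\sum_rb_r\,\E\sum_{i,j}a_{ij}\bigl(\ell_i\epsilon_i^{(r)}\bigr)\bigl(\ell_j\epsilon_j^{(r)}\bigr).
\]
The triangle inequality gives the bound on $K_\Gamma^{\R}$. The case $\ell_1=\cdots=\ell_n=1$ gives the bound on $K_\gamma^{\R}$.
\end{proof}

\begin{lemma}[Construction of Kernels]\label{lem:kernels}
If $\sigma$ is a symmetric preprocessor, then $h\circ\sigma$ is a symmetric rounding kernel. A product of two symmetric rounding kernels is again one.
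\end{lemma}

\begin{proof}
Let $X$ be the Gram matrix of unit vectors $x_1,\ldots,x_n$, and put
\[
 U(x)\colonequals\bigoplus_{m\geq0}c_m^{1/2}\,x^{\otimes m}.
\]
The vectors $U(x_i)$ have norm one, and $\ip{U(x_i)}{U(x_j)}=\sigma(X_{ij})$. Applying \eqref{eq:h} in their span proves the first assertion. For the second, multiply two independent sign vectors coordinatewise.
\end{proof}

\begin{remark}\label{rk:FL}
Expanding $t=\sin(\frac\pi2h(t))$ in powers of $h$ and applying the two lemmas gives the bound $K_\gamma^{\R}\leq\sinh(\pi/2)$ of \cite{FL}.

The complex bound is obtained in the same way. Let $\mathfrak h(z)$ be the correlation of the phases of two standard complex Gaussians with correlation $z$. Haagerup \cite{Haagerup} proved that
\[
 z=\frac4\pi\,\mathfrak h(z)-\sum_{k\geq1}b_k\,\mathfrak h(z)^{k+1}\,\overline{\mathfrak h(z)}^{\,k},\qquad\forall\,|z|\leq1,
\]
with all $b_k\geq0$. Setting $z=1$ shows that $\sum_kb_k=4/\pi-1$. Each function $\mathfrak h^{k+1}\overline{\mathfrak h}^{\,k}$ is realized by multiplying independent phase roundings and their conjugates. Hence $K_\gamma^{\C}\leq8/\pi-1$.
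\end{remark}

\section{Choice of the Two Kernels}

Put
\begin{equation}\label{eq:rho}
 \kappa\colonequals\frac{\pi}{2u(1)}=\frac{\pi}{\pi-2}\in(2.7,\,2.8),\qquad
 \rho(t)\colonequals\sin(\kappa u(t)),
\end{equation}
as in \eqref{eq:rho-intro}. The two branches of our scheme are
\[
 K_1\colonequals h,\qquad K_2\colonequals h\circ\rho.
\]
For $t\in[-1,1]$ we have $|\kappa u(t)|\leq\pi/2$. So $\arcsin\rho(t)=\kappa u(t)$, and $K_2(t)=u(t)/u(1)$. Consequently
\begin{equation}\label{eq:identity}
 \frac\pi2K_1(t)-\Big(\frac\pi2-1\Big)K_2(t)=\arcsin t-u(t)\stackrel{\eqref{eq:u}}{=}t,\qquad\forall\,t\in[-1,1].
\end{equation}
The function $K_1$ is a symmetric rounding kernel by \eqref{eq:h}. For $K_2$ we need the following statement, which is proved in the next section.

\begin{lemma}[Positivity]\label{lem:positive}
The function $\rho$ is a symmetric preprocessor.
\end{lemma}

\section{Certifying the Upper Bound}

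The function $\rho$ is odd and holomorphic in the unit disc. Write $\rho(t)=\sum_{m\text{ odd}}\rho_mt^m$ there.

\subsection{The coefficients through degree 11}\label{sec:prefix}
By \eqref{eq:u},
\[
 u(t)=\frac{t^3}{6}+\frac{3t^5}{40}+\frac{5t^7}{112}+\frac{35t^9}{1152}+\frac{63t^{11}}{2816}+O(t^{13}),
 \qquad
 u(t)^3=\frac{t^9}{216}+\frac{t^{11}}{160}+O(t^{13}).
\]
Since $\rho=\kappa u-\kappa^3u^3/6+O(t^{15})$, we have $\rho_1=0$ and $\rho_3,\rho_5,\rho_7>0$. As $\kappa^2<8$, also
\[
 \frac{\rho_9}{\kappa}=\frac{35}{1152}-\frac{\kappa^2}{1296}>0,\qquad
 \frac{\rho_{11}}{\kappa}=\frac{63}{2816}-\frac{\kappa^2}{960}>0.
\]

\subsection{The coefficients of degree at least 13}\label{sec:tail}
The principal branch of the arcsine is holomorphic on $\Omega\colonequals\C\setminus((-\infty,-1]\cup[1,\infty))$, and hence so are $u$ and $\rho$. This branch maps the upper half plane onto the half strip $\{|\Rea w|<\pi/2,\ \Ima w>0\}$. It extends continuously to the closed upper half plane, with
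\[
 \arcsin(t+i0)=\frac\pi2+i\arccosh t,\qquad\forall\,t\geq1.
\]
Therefore $\kappa u(t+i0)=\pi/2-\kappa(t-1)+i\kappa\arccosh t$ by \eqref{eq:rho}. Using $\Ima\sin(a+ib)=\cos a\sinh b$ for real $a,b$, we obtain
\begin{equation}\label{eq:jump}
 \Ima\rho(t+i0)=\sin\bigl(\kappa(t-1)\bigr)\sinh(\kappa\arccosh t),\qquad\forall\,t\geq1.
\end{equation}

Fix an odd $m$, and write $\rho_m$ as the integral of $(2\pi i)^{-1}\rho(z)z^{-m-1}$ over $|z|=1/2$. Apply Cauchy's theorem to the upper and lower halves of the annulus $1/2\leq|z|\leq2$. On each closed half, $\rho$ is continuous when its boundary values are taken from inside that half. The integrals over $\pm[1/2,1]$ cancel. Since $\rho(\overline z)=\overline{\rho(z)}$ and $\rho(-z)=-\rho(z)$, the two slits $\pm[1,2]$ contribute equally, and
\begin{equation}\label{eq:cauchy}
 \rho_m=\frac2\pi\int_1^2\frac{\Ima\rho(t+i0)}{t^{m+1}}\,dt+\frac1{2\pi i}\int_{|z|=2}\frac{\rho(z)}{z^{m+1}}\,dz.
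\end{equation}

We first bound the second integral. Let $|z|=2$ and $\Ima z>0$, and write $\arcsin z=a+ib$, so that $b>0$. From $|\sin(a+ib)|^2=\sin^2a+\sinh^2b$ we get $\sinh b\leq2\leq\cosh b$, so $1<b<3/2$. Since $0<\Ima z\leq2$, it follows that $|\Ima u(z)|=|b-\Ima z|<3/2$. Thus
\begin{equation}\label{eq:circle}
 |\rho(z)|\leq\cosh\bigl(\kappa\Ima u(z)\bigr)<\cosh(4.2)<34.
\end{equation}
By conjugation, the same bound holds on the lower half of the circle.

Now consider the first integral. Its integrand is nonnegative on $[1,2]$ by \eqref{eq:jump}, because $\kappa<\pi$. For $1\leq t\leq3/2$ we have $0\leq\kappa(t-1)<\pi/2$. The concavity of $\sin$ on $[0,\pi/2]$ and the convexity of $\sinh$ on $[0,\infty)$ then give
\[
 \sin\bigl(\kappa(t-1)\bigr)\geq\frac{2\kappa}\pi(t-1),\qquad
 \sinh(\kappa\arccosh t)\geq\kappa\sqrt{t^2-1}\geq2\kappa(t-1).
\]
Hence
\begin{equation}\label{eq:slit}
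 \frac2\pi\Ima\rho(t+i0)\geq\frac{8\kappa^2}{\pi^2}(t-1)^2
 \stackrel{\eqref{eq:rho}}{=}\frac{8(t-1)^2}{(\pi-2)^2}\geq6(t-1)^2,\qquad\forall\,1\leq t\leq\frac32.
\end{equation}

Let $m\geq13$. Then $(2/t)^m\geq(2/t)^{13}$ on $[1,3/2]$, so \eqref{eq:cauchy}, \eqref{eq:circle} and \eqref{eq:slit} imply
\[
 2^m\rho_m\geq6\cdot2^{13}\int_1^{3/2}\frac{(t-1)^2}{t^{14}}\,dt-34.
\]
Since $(2/3)^{11}=2048/177147<1/84$,
\[
 \int_1^{3/2}\frac{(t-1)^2}{t^{14}}\,dt=\frac1{858}-\frac2{143}\Big(\frac23\Big)^{11}>\frac1{1001}.
\]
We conclude that
\begin{equation}\label{eq:tail}
 2^m\rho_m>\frac{6\cdot8192}{1001}-34>15,\qquad\text{for all odd }m\geq13.
\end{equation}

\subsection{Completing the upper bound}

\begin{proof}[Proof of Lemma \ref{lem:positive}]
All coefficients are nonnegative by Section \ref{sec:prefix} and \eqref{eq:tail}. By monotone convergence, $\sum_m\rho_m=\lim_{t\uparrow1}\rho(t)=\sin(\pi/2)=1$. In particular, the series represents $\rho$ on all of $[-1,1]$.
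\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decomp}]
By Lemmas \ref{lem:positive} and \ref{lem:kernels}, $K_2$ is a symmetric rounding kernel. Choose $\delta$ with $\E[\delta_i\delta_j]=K_2(\ip{x_i}{x_j})$ for all $i,j$. Multiplying \eqref{eq:identity} by $2/\pi$ and using \eqref{eq:h} gives \eqref{eq:decomp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, Upper Bounds]
Lemma \ref{lem:bound} and \eqref{eq:identity} show that $K_\gamma^{\R}$ and $K_\Gamma^{\R}$ are at most $\pi/2+(\pi/2-1)=\pi-1$. The complex upper bound is in Remark \ref{rk:FL}.
\end{proof}

\section{The Lower Bound}

Let $\F\in\{\R,\C\}$, and let $G$ be a standard Gaussian in $\F$, normalized by $\E|G|^2=1$. Then
\[
 \beta\colonequals(\E|G|)^2=\begin{cases}2/\pi,&\F=\R,\\ \pi/4,&\F=\C.\end{cases}
\]
Fix $d\geq2$. Partition $S(\F^d)$ into finitely many nonempty Borel sets of diameter at most $1/d$. Let $w_1,\ldots,w_n$ be their normalized surface measures, and pick a point $x_i$ in the $i$th set. Let $\Theta$ be uniform on $S(\F^d)$, and let $I$ be the index of the set containing $\Theta$. For $e\in S(\F^d)$, put
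\[
 Y_e\colonequals\sqrt d\,|\ip{x_I}{e}|.
\]
This variable is within $d^{-1/2}$ of $\sqrt d\,|\ip\Theta e|$. The law of the latter does not depend on $e$, has second moment one, and converges to the law of $|G|$ as $d\to\infty$. So, for every Lipschitz function $\psi$,
\begin{equation}\label{eq:limit}
 \lim_{d\to\infty}\ \sup_{e\in S(\F^d)}\bigl|\E\psi(Y_e)-\E\psi(|G|)\bigr|=0.
\end{equation}

For $\lambda>0$, define a Hermitian matrix $A$ by
\[
 a_{ij}\colonequals d\,w_iw_j\ip{x_j}{x_i}-\lambda w_i1_{\{i=j\}}.
\]
The $d\times d$ positive semidefinite matrix $\Sigma\colonequals\sum_iw_ix_ix_i^*$ has trace one. Hence
\begin{equation}\label{eq:vector}
 \sum_{i,j}a_{ij}\ip{x_i}{x_j}=d\tr(\Sigma^2)-\lambda\geq1-\lambda.
\end{equation}
For scalars $\epsilon_1,\ldots,\epsilon_n\in\F$ we have
\[
 Q(\epsilon)\colonequals\sum_{i,j}a_{ij}\epsilon_i\overline{\epsilon_j}=d\,\bigl\|\E[\overline{\epsilon_I}\,x_I]\bigr\|^2-\lambda\E|\epsilon_I|^2,
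\]
and therefore
\begin{equation}\label{eq:scalar}
 -\lambda\E|\epsilon_I|^2\leq Q(\epsilon)\leq\sup_e\bigl(\E[|\epsilon_I|Y_e]\bigr)^2-\lambda\E|\epsilon_I|^2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}, Lower Bounds]
First take $\lambda\colonequals\frac12\sup_e(\E Y_e)^2$. If $|\epsilon_i|=1$ for all $i$, then $|Q(\epsilon)|\leq\lambda$ by \eqref{eq:scalar}. So \eqref{eq:vector} gives $K_\gamma^{\F}\geq1/\lambda-1$. By \eqref{eq:limit}, $\lambda\to\beta/2$ as $d\to\infty$. Thus $K_\gamma^{\F}\geq2/\beta-1$, which equals $\pi-1$ for $\F=\R$ and $8/\pi-1$ for $\F=\C$.

For the ball constant, let $\F=\R$ and $\tau\colonequals0.44$, and take instead
\[
 \lambda\colonequals\sup_e\Big(\E[\min(Y_e,\tau)^2]+\bigl(\E(Y_e-\tau)_+\bigr)^2\Big).
\]
If $|\epsilon_i|\leq1$ for all $i$, two applications of the Cauchy--Schwarz inequality give
\[
 \E[|\epsilon_I|Y_e]\leq(\E\epsilon_I^2)^{1/2}\bigl(\E[\min(Y_e,\tau)^2]\bigr)^{1/2}+\E(Y_e-\tau)_+\leq(1+\E\epsilon_I^2)^{1/2}\lambda^{1/2}.
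\]
Hence $|Q(\epsilon)|\leq\lambda$ by \eqref{eq:scalar}, and $K_\Gamma^{\R}\geq1/\lambda-1$ by \eqref{eq:vector}. Put
\[
 P\colonequals\mathbb P(|G|>\tau)\in(0.6599,\,0.6600),\qquad
 \varphi\colonequals(2\pi)^{-1/2}e^{-\tau^2/2}\in(0.3621,\,0.3622).
\]
By \eqref{eq:limit} and integration by parts,
\[
 \lim_{d\to\infty}\lambda=\bigl(1-(1-\tau^2)P-2\tau\varphi\bigr)+(2\varphi-\tau P)^2<0.1493+0.4341^2<0.3378.
\]
Therefore $K_\Gamma^{\R}>1/0.3378-1>1.96$.
\end{proof}

\section{The Approximation Thresholds}

\subsection{The algorithms}
We state the rounding guarantee for the sign-invariant feasible sets that occur in the work of Nesterov and Ye.

\begin{lemma}[Rounding Guarantee]\label{lem:rounding}
Let $\mathcal X\subset\R^n$ be compact and invariant under changing the sign of any coordinate. Let $A$ be real symmetric, and let $X$ be real positive semidefinite with $\ell\colonequals(X_{11}^{1/2},\ldots,X_{nn}^{1/2})\in\mathcal X$. Write $X_{ij}=\ell_i\ell_j\ip{x_i}{x_j}$ with unit vectors $x_i$, and put $y_i\colonequals\ell_i\sgn\ip{x_i}{g}$ for a standard Gaussian vector $g$. Then $y\in\mathcal X$ and
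\[
 \E[y^TAy]\geq\frac2\pi\ip AX+\Big(1-\frac2\pi\Big)\min_{v\in\mathcal X}v^TAv.
\]
\end{lemma}

\begin{proof}
Multiply \eqref{eq:decomp} by $a_{ij}\ell_i\ell_j$ and sum over $i,j$. Both $y$ and $(\ell_i\delta_i)_{i=1}^n$ lie in $\mathcal X$.
\end{proof}

The vector $\delta$ is used only in the analysis, so the algorithm never computes $\rho$.

\begin{proof}[Proof of Theorem \ref{thm:threshold}, Lower Bounds on $\alpha_2$ and $\alpha_3$]
Let $f$ be a nonconstant polynomial of degree at most two on $D$, where $D=\{-1,1\}^n$ or $D=[-1,1]^n$. In the first case we take $f$ to be multilinear. Write $f(y)=(1,y)^TA(1,y)$, with $A$ symmetric and indexed by $0,\ldots,n$. Put $\mathcal X\colonequals\{-1,1\}\times D$. At $(y_0,y)\in\mathcal X$ the quadratic form of $A$ equals $f(y_0y)$, so it has the same range as $f$.

Let $\Delta\colonequals f_{\max}-f_{\min}$, and fix $0<\eta<1/4$. Every nonconstant coefficient of $f$ is at most $\Delta$ in absolute value. So semidefinite programming finds, in polynomial time, a positive semidefinite $X$ with $(X_{ii}^{1/2})_{i=0}^n\in\mathcal X$ and $\ip AX\geq f_{\max}-\eta\Delta$. (As usual, errors of finite precision are absorbed into $\eta$.) Lemma \ref{lem:rounding} produces a random point $y\in D$ for which
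\[
 Z\colonequals\frac{f(y)-f_{\min}}\Delta\in[0,1]\qquad\text{satisfies}\qquad\E Z\geq\frac2\pi-\eta.
\]
Markov's inequality for $1-Z$ gives $\mathbb P(Z\geq2/\pi-2\eta)\geq\eta$. The best of $\lceil2/\eta\rceil$ independent samples thus has differential ratio $2/\pi-2\eta$ with probability at least $2/3$. This proves the quadratic case, for both the cube and the box.

For degree three we use the reduction to degree two recorded in \cite{CT}. Let $f$ have degree at most three on $\{-1,1\}^n$, and put $\widetilde f(y)\colonequals(f(y)+f(-y))/2$. Then $\widetilde f$ has degree at most two, $\widetilde f_{\min}\geq f_{\min}$, and $\widetilde f_{\max}\geq(f_{\max}+f_{\min})/2$. If $y$ has differential ratio $\alpha\in[0,1]$ for $\widetilde f$, then
\[
 \max\bigl(f(y),f(-y)\bigr)\geq\alpha\widetilde f_{\max}+(1-\alpha)\widetilde f_{\min}\geq f_{\min}+\frac\alpha2(f_{\max}-f_{\min}).
\]
Hence $\alpha_3\geq\alpha_2/2\geq1/\pi$.
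\end{proof}

\subsection{Hardness}
We use two known results. The first is the gap version of \cite[Theorem 1.3]{BRS}, which is what the reduction there proves. It is stated in \cite{BRS} for the norm of an operator from $\ell_2$ to $\ell_1$, whose square is the maximum $M$ below.

\begin{theorem}[\cite{BRS}]\label{thm:BRS}
Fix a sufficiently small $\eta>0$. Given a rational positive semidefinite $N\times N$ matrix $A$, put $M\colonequals\max_{y\in\{-1,1\}^N}y^TAy$. It is NP-hard to distinguish $M\geq1$ (the yes case) from $M\leq2/\pi+\eta$ (the no case).
\end{theorem}

\begin{theorem}[\cite{Hastad}]\label{thm:Hastad}
Fix a sufficiently small $\eta>0$. Consider systems of equations $s_is_js_k=\sigma$ in unknowns $s\in\{-1,1\}^m$, where $i,j,k$ are distinct and $\sigma\in\{-1,1\}$. It is NP-hard to distinguish systems in which some $s$ satisfies a fraction at least $1-\eta$ of the equations (the yes case) from systems in which every $s$ satisfies a fraction at most $1/2+\eta$ (the no case).
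\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:threshold}, Upper Bounds on $\alpha_k$]
If $f\geq0$ and $0\leq\alpha\leq1$, then \eqref{eq:diff} implies $f(y)\geq\alpha f_{\max}$. So it suffices to produce nonnegative polynomials whose maxima have the required gap between the yes and no cases. In degree two this is Theorem \ref{thm:BRS}. It also covers the box, since a positive semidefinite form is nonnegative there and attains its maximum at a vertex.

For higher degrees, apply the reductions of Theorems \ref{thm:BRS} and \ref{thm:Hastad} to the same satisfiability instance. The two outputs are then both in the yes case or both in the no case. Let $(i,j,k,\sigma)$ be a uniformly random equation, with its three indices listed in uniformly random order. Define a symmetric trilinear form on $\R^m$ by
\[
 T(r,s,z)\colonequals\E[\sigma r_is_jz_k].
\]
In the yes case, some $s^*\in\{-1,1\}^m$ satisfies a fraction at least $1-\eta$ of the equations, so $T(s^*,s^*,s^*)\geq1-2\eta$. In the no case, $T(s,s,s)\leq2\eta$ on $\{-1,1\}^m$. This cubic form is odd and affine in each variable, so $|T(s,s,s)|\leq2\eta$ on $[-1,1]^m$. The polarization identity
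\[
 T(r,s,z)=\frac1{48}\sum_{e\in\{-1,1\}^3}e_1e_2e_3\,T(v_e,v_e,v_e),\qquad v_e\colonequals e_1r+e_2s+e_3z,
\]
then shows that, in the no case,
\begin{equation}\label{eq:polar}
 |T(r,s,z)|\leq\frac{8\cdot27\cdot2\eta}{48}=9\eta,\qquad\forall\,r,s,z\in[-1,1]^m.
\end{equation}

\emph{Degree three.} Put $q(y)\colonequals y^TAy$. For $y_1,\ldots,y_m\in\{-1,1\}^N$ and $z\in\{-1,1\}^m$, define
\begin{equation}\label{eq:cubic}
\begin{aligned}
 f(y_1,\ldots,y_m,z)&\colonequals\E\,q(y_i+\sigma z_ky_j)\\
 &=\E\bigl[q(y_i)+q(y_j)\bigr]+2\,\E\bigl[\sigma z_k\langle A^{1/2}y_i,A^{1/2}y_j\rangle\bigr].
\end{aligned}
\end{equation}
The first expression shows that $f\geq0$. The second uses $z_k^2=1$, and it shows that $f$ has degree at most three.

In the yes case, let $y^*$ maximize $q$, and set $y_i\colonequals s_i^*y^*$ and $z\colonequals s^*$. Then $y_i+\sigma z_ky_j=2s_i^*y^*$ for every satisfied equation, so $f_{\max}\geq4(1-\eta)$.

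In the no case, fix $z$. By \eqref{eq:polar}, the quadratic form $s\mapsto T(s,s,z)$ is at most $9\eta$ in absolute value on $[-1,1]^m$. The vectors $A^{1/2}y_i$ have squared norm at most $M$, and $K_\Gamma^{\R}<3$ by Theorem \ref{thm:main}. So the last expectation in \eqref{eq:cubic} is at most $27\eta M$, and
\[
 f_{\max}\leq(2+54\eta)M\leq(2+54\eta)\Big(\frac2\pi+\eta\Big).
\]
The ratio of this bound to $4(1-\eta)$ tends to $1/\pi$ as $\eta\to0$. Hence $\alpha_3\leq1/\pi$ unless $\mathrm{NP}\subseteq\mathrm{BPP}$.

\emph{Degree four.} This case needs only Theorem \ref{thm:Hastad}. For $s\in\{-1,1\}^m$, put
\[
 f(s)\colonequals\E\Big[\bigl(\E[\sigma s_is_j\mid k]\bigr)^2\Big].
\]
This polynomial is nonnegative and has degree at most four. In the yes case, the Cauchy--Schwarz inequality gives $f(s^*)\geq T(s^*,s^*,s^*)^2\geq(1-2\eta)^2$. In the no case, since the conditional expectation lies in $[-1,1]$,
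\[
 f(s)\leq\E\bigl|\E[\sigma s_is_j\mid k]\bigr|=\max_{z\in\{-1,1\}^m}T(s,s,z)\stackrel{\eqref{eq:polar}}{\leq}9\eta.
\]
Letting $\eta\to0$ shows that $\alpha_4=0$ unless $\mathrm{NP}\subseteq\mathrm{BPP}$. The same conclusion follows in all higher degrees.
\end{proof}

\section{One-Query Quantum Algorithms}

On input $x\in\{-1,1\}^n$, a one-query quantum algorithm prepares a fixed unit vector $\psi\in\C^{n+1}\otimes\C^w$, applies the oracle $O_x\colonequals\diag(1,x_1,\ldots,x_n)\otimes\mathrm{Id}$, and performs a fixed measurement with outcomes $\pm1$. Its expected output is $\ip{HO_x\psi}{O_x\psi}$ for a Hermitian matrix $H$ of operator norm at most one, and every such $H$ comes from a measurement. The next lemma is a form of the one-query case of the characterization of quantum query algorithms in \cite{ABP}. We include a direct proof.

\begin{lemma}\label{lem:query}
Let $A$ be a real symmetric matrix indexed by $0,\ldots,n$. The function $p(x)\colonequals(1,x)^TA(1,x)$ on $\{-1,1\}^n$ is the expected output of a one-query quantum algorithm if and only if $\|A\|_\gamma\leq1$.
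\end{lemma}

\begin{proof}
Two symmetric matrices define the same $p$ exactly when their difference is diagonal with trace zero. Such a difference does not affect $\|\cdot\|_\gamma$.

Suppose that an algorithm has expected output $p$. Write $\psi=\sum_{i=0}^ne_i\otimes\psi_i$, and put $b_{ij}\colonequals\Rea\ip{H(e_i\otimes\psi_i)}{e_j\otimes\psi_j}$. The symmetric matrix $B=(b_{ij})$ defines $p$, and $|r^TBr|\leq\sum_ir_i^2\|\psi_i\|^2$ for all $r\in\R^{n+1}$. Apply this to each coordinate of a family of unit vectors and sum. The result is $\|A\|_\gamma=\|B\|_\gamma\leq\sum_i\|\psi_i\|^2=1$.

Conversely, suppose that $\|A\|_\gamma\leq1$. Then $\ip{\pm A}{X}\leq1$ for all correlation matrices $X$. The identity matrix is strictly feasible, so semidefinite duality gives diagonal matrices $D_+,D_-$ with $D_\pm\succeq\pm A$ and $\tr D_\pm\leq1$. After increasing an entry, we may assume that both traces equal one. Put
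\[
 D\colonequals\frac{D_++D_-}2,\qquad B\colonequals A+\frac{D_--D_+}2.
\]
Then $B$ defines $p$, $\tr D=1$, and $-D\preceq B\preceq D$. So $B=D^{1/2}HD^{1/2}$ for a symmetric $H$ of operator norm at most one. This $H$ and the unit vector $\psi\colonequals(D_{ii}^{1/2})_{i=0}^n$ give the required algorithm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quantum}]
Every polynomial $p$ of degree at most two has the form in Lemma \ref{lem:query}, and $\max_x|p(x)|=\|A\|_\theta$. By that lemma, $p/K$ is the expected output of a one-query algorithm for all such $p$ bounded by one if and only if $K\geq K_\gamma^{\R}$. Now apply \eqref{eq:main}.
\end{proof}

\end{document}
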